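\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oV}{\overline{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\Box$\end{trivlist}}

\begin{document}
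\begin{center}
\textbf{WHITE NOISE LIMITS OF A HEAVY-TAILED KINETIC EQUATION\\ AND THE CRITICAL CAUCHY HEAT FLOW}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\footnotesize We find the large-scale limit of a one-dimensional kinetic equation with equilibrium tail $|v|^{-1-\alpha}$, $1\le\alpha<2$, in a weak random medium that varies on the microscopic scale in both time and space. For $\alpha>1$ the limit solves the fractional heat equation with multiplicative space-time white noise. For $\alpha=1$ that equation is scaling critical. We construct a flow of random measures that takes its place and characterize it by moment conditions. This flow is the limit of the kinetic equation, and also of the Cauchy directed polymer in its critical window. It is independent of the white noise to which the medium converges.
\end{abstract}

\section{Introduction}
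The subject of this paper is the kinetic equation
\begin{equation}\label{eq}
\partial_tf^{\eps}+\frac{1}{\eps^{\alpha-1}}v\,\partial_xf^{\eps}=\frac{1}{\eps^{\alpha}}Lf^{\eps}+\frac{1}{\eps^{\alpha}}\Big(\beta\, m\Big(\frac{t}{\eps^{\alpha}},\frac{x}{\eps}\Big)-c_\beta\Big)f^{\eps}\quad\text{in }\R^+_t\times\R_x\times\R_v,
\end{equation}
started from a probability density $f_0(x,v)$. Here $1\le\alpha<2$ and $Lf=F\int f\,\dd v-f$. The equilibrium $F$ is an even, bounded, a.e.\ positive probability density with
\begin{equation}\label{tail}
F(v)\sim\kappa_0|v|^{-1-\alpha}\qquad\text{as }|v|\to\infty .
\end{equation}
The random field $m$ is a local growth rate (Section \ref{medium}), $\beta>0$ is its amplitude, and the constant $c_\beta$ removes the mean growth. We look for the limit of $\rho^\eps=\int f^\eps\,\dd v$ when $\beta$ and $\eps$ go to $0$.\\

\noindent Without the medium, the limit is a fractional heat equation, by Mellet, Mischler and Mouhot \cite{MMM}. De Moor \cite{DM}, following Debussche and Vovelle \cite{DV}, added a medium $m(t/\eps^\alpha,x)$ that is fast in time but regular on the macroscopic scale in space. He obtained a fractional stochastic equation with a trace-class noise. In \eqref{eq} the medium has no macroscopic structure at all, and the formal limit is
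\begin{equation}\label{she}
\partial_t\rho=-\kappa(-\Delta)^{\frac\alpha2}\rho+\sigma\rho\,\Xi ,
\end{equation}
where $\Xi$ is a space-time white noise. The estimates on perturbed test functions in \cite{DV,DM} are not uniform in this regime.\\

\noindent For $\alpha>1$, equation \eqref{she} has an It\^o solution, and we prove that $\rho^\eps$ converges to it. Results of this kind are known for the ordinary heat equation with a random potential \cite{HP,CS,GT1}, and for long-range polymers with independent weights \cite{CSZ1}.\\

\noindent Our main concern is $\alpha=1$. Equation \eqref{she} is then invariant under scaling, and neither It\^o calculus nor the theories of subcritical singular equations apply. Caravenna, Sun and Zygouras \cite{CSZ2} studied its lattice version, the Cauchy directed polymer. They found a phase transition at a disorder strength of order $(\log\eps^{-1})^{-1/2}$, with Gaussian field fluctuations below it. For the planar heat equation, which is also critical, they later constructed a non-Gaussian limit at the transition, the critical 2d stochastic heat flow \cite{CSZ4}. Tsai \cite{Ts} characterized that flow by its first four moments, and its domain of attraction was enlarged in \cite{Su,DHP}. Wei and Yu \cite{WY} treated the marginal pinning model. To our knowledge, no limit had been constructed at the transition for $\alpha=1$, even on the lattice.

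We construct this limit and prove that it is universal. In particular, for every small $\beta$ there is a scale $\eps=\exp(-(2\pi^2\kappa_0+o(1))/\beta^2)$ on which the solution of \eqref{eq} is close to it in law. In contrast with \cite{DM}, the limit is independent of the limiting noise, so it does not solve any equation in which it is a function of that noise. For the planar flow this phenomenon was proved in \cite{GT2,CD}.\\

\noindent Several ideas come from earlier work. The exchange of time windows in Section \ref{conv} is due to Tsai \cite{Ts}, after the Lindeberg argument of \cite{CSZ4}; he also suggested that two moments and a higher moment bound should suffice. Grouping collisions into runs of one pair, and summing with a Hilbert-type inequality, goes back to \cite{DFT,CSZ3,GQT,CZ}. Criticality is defined through a principal eigenvalue in \cite{DHP}, and our equation for $\eps$ is of the same nature. We handle time correlations with a tilted chain of path segments, as in \cite{GRZ}, and with Nummelin's splitting \cite{Nu}.

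The planar proofs use Gaussian or rapidly decaying heat kernels. Here the kernel has no first moment, and a fast particle crosses arbitrarily many correlation lengths in unit time. We therefore prove moment bounds that use only the on-diagonal decay of the kernel. We also give a characterization of the limit for which no moment above the second has to be computed.

\section{Preliminaries and main result}
\subsection{Notations}
We write $\E$ for the expectation over the medium and $\bE$ for the expectation over particles. We set
$$\kappa:=\kappa_0\,\Gamma(1+\alpha)\int_\R\frac{1-\cos w}{|w|^{1+\alpha}}\,\dd w ,$$
so that $\kappa=\pi\kappa_0$ if $\alpha=1$. Let $q_t$ be the density with Fourier transform $e^{-\kappa t|\theta|^\alpha}$, and let $\cP_t$ be convolution with $q_t$. For $\lambda>1$ and $\theta\in\R$, define
$$G_t(\theta):=\int_\R q_t(x)^2e^{i\theta x}\,\dd x,\qquad D(\lambda,\theta):=\int_0^\infty\big(e^{-t}G_t(0)-e^{-\lambda t}G_t(\theta)\big)\,\dd t .$$
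By Plancherel's formula, $0<G_t(\theta)\le G_t(0)=G_1(0)t^{-1/\alpha}$. Hence $D>0$. If $\alpha=1$, then $G_1(0)=1/(2\pi\kappa)$ and
\begin{equation}\label{Dcauchy}
D(\lambda,\theta)=\frac1{2\pi\kappa}\Big(\log(\lambda+\kappa|\theta|)-\frac{\kappa|\theta|}{\lambda+\kappa|\theta|}\Big).
\end{equation}
If $\alpha>1$, we define $\sigma>0$ by $\sigma^{-2}:=\int_0^\infty e^{-t}G_t(0)\,\dd t$. We denote by $\cK$ the nonnegative measure on $[0,\infty)\times\R$ such that
\begin{equation}\label{defK}
\int e^{-\lambda\tau+i\theta z}\,\cK(\dd\tau,\dd z)=\frac1{D(\lambda,\theta)},\qquad\lambda>1,\ \theta\in\R .
\end{equation}
Its existence is part of Proposition \ref{renewal}.

For a nonnegative measure $Z$ on $\R^2$, we write $Z(g,h)=\iint g(x)h(y)Z(\dd x,\dd y)$, and we write $gZ$ and $Zh$ for the measures on $\R$ obtained by integrating one variable. We identify $\cP_t$ with $q_t(y-x)\,\dd x\dd y$ and set
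$$Z\cP_tZ'(g,h):=\iint(gZ)(\dd x)\,q_t(y-x)\,(Z'h)(\dd y).$$
Spaces of Radon measures carry the vague topology, and $\mathcal M$ is the space of nonnegative Radon measures on $\R$.

\subsection{The random perturbation}\label{medium}
Let $(\omega(k,z))_{k,z\in\Z}$ be i.i.d., with mean $0$ and variance $1$. We assume that $\Lambda(\beta):=\log\E e^{\beta\omega(0,0)}$ is finite near $0$. For the kinetic equation we assume moreover that $\omega$ is bounded, and we take
$$m(t,x):=\sum_{k,z\in\Z}\omega(k,z)\,\varphi(t-k,x-z).$$
Here $\varphi\ge0$ is bounded, even in $x$, has integral $1$, and is supported in $[0,r]\times[-r,r]$ for some integer $r\geq1$. Thus $m$ is non-Gaussian and correlated in time and space. The field $\Xi^\eps(t,x):=\eps^{-(1+\alpha)/2}m(t/\eps^\alpha,x/\eps)$, tested against functions of $C_c(\R^2)$, converges in law to a white noise.

\subsection{Resolution of the kinetic equation}
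Let $(X_t,\dot X_t)$ be the position and velocity of a particle whose velocity is resampled from $F$ at rate $1$. Since $m$ is bounded, \eqref{eq} has a unique mild solution in $C(\R^+,L^1(\R^2))$. With $N:=\eps^{-\alpha}$, the Feynman--Kac formula reads
\begin{equation}\label{FK}
\int\rho^\eps(t,x)h(x)\,\dd x=\bE\Big[\exp\Big(\int_0^{Nt}(\beta m(s,X_s)-c_\beta)\,\dd s\Big)h(\eps X_{Nt})\Big],
\end{equation}
where $(\eps X_0,\dot X_0)$ has density $f_0$. We set $\rho_0:=\int f_0\,\dd v$.

\subsection{The limit flow}
For a family $(\cZ_{s,t})_{s<t}$ of measures on $\R^2$, we let $\cZ_{s,s}$ be the identity. The reversed family is $\cZ^*_{s,t}(g,h):=\cZ_{-t,-s}(h,g)$.

\begin{definition}\label{flow}
A heat flow of index $\alpha$ is a family $(\cZ_{s,t})_{s<t}$ of random nonnegative Radon measures on $\R^2$ with the following properties.
\begin{enumerate}
\item[$(i)$] Its restrictions to time intervals with disjoint interiors are independent.
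\item[$(ii)$] $\E\cZ_{s,s+t}=\cP_t$. For $g,g',h,h'\in C_c(\R)$, the covariance of $\cZ_{s,s+t}(g,h)$ and $\cZ_{s,s+t}(g',h')$ is $\int\Psi\,\dd\cK$, where
\begin{equation}\label{Psi}
\Psi(\tau,z):=\int_0^{(t-\tau)_+}\!\!\int_\R(\cP_ug\,\cP_ug')(x)\,(\cP_{t-\tau-u}h\,\cP_{t-\tau-u}h')(x+z)\,\dd x\,\dd u .
\end{equation}
\item[$(iii)$] Let $T,\gamma>0$ and $\Theta\ge1$. For every probability density $g\le\Theta$ and all $s\le t<t'\le u\le s+T$,
\begin{align}
\E\,\cZ_{s,u}(g,1)^4&\le C_{T,\gamma}\,\Theta^\gamma,\label{ax1}\\
\big\|\E\big(g\cZ_{s,u}-g\cZ_{s,t}\cP_{t'-t}\cZ_{t',u}\big)^{\otimes4}\big\|_{TV}&\le C_{T,\Theta}\,(t'-t)^{7/5}.\label{ax2}
\end{align}
The same bounds hold for $\cZ^*$.
\end{enumerate}
\end{definition}
In \eqref{ax2}, the norm is the total variation of a signed measure on $\R^4$. This bound is a quantitative Chapman--Kolmogorov equation: it controls the effect of removing the disorder from $[t,t']$.

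\subsection{Main result}
\begin{theorem}\label{thflow}
For $1\le\alpha<2$ and $\kappa>0$, there is a heat flow $\cZ$ of index $\alpha$, and its finite-dimensional distributions are unique. For $g,h\in C_c(\R)$, all moments of $\cZ_{s,t}(g,h)$ are finite. If $\alpha>1$, then $\cZ$ has the law of the fundamental solution of the It\^o equation \eqref{she}.
\end{theorem}
For $\alpha=1$, we call $\cZ$ the \emph{critical Cauchy heat flow}. It has positive variance by $(ii)$ and is nonnegative, so it is not Gaussian.

\begin{theorem}\label{thkin}
There are a constant $c_\beta=O(\beta^2)$ and a scale $\eps=\eps(\beta)$, with
$$\beta^2\log\frac1\eps\underset{\beta\to0}{\longrightarrow}2\pi^2\kappa_0\quad\text{if }\alpha=1,\qquad\qquad\beta=\sigma\eps^{\frac{\alpha-1}2}\quad\text{if }\alpha>1,$$
such that the following holds as $\beta\to0$. For every $f_0$ and $T>0$, $\rho^\eps$ converges in law in $C([0,T],\mathcal M)$ to a continuous version of $t\mapsto\rho_0\cZ_{0,t}$. If $\alpha=1$, the convergence holds jointly with that of $\Xi^\eps$, and the two limits are independent.
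\end{theorem}

\noindent The next result concerns the Cauchy directed polymer. Let $S$ be a symmetric random walk on $\Z$ with $\bP(S_1=x)\sim\kappa/(\pi x^2)$, let $S'$ be an independent copy, and set
$$Z_{k,l}(x,y):=\bE\Big[\prod_{j=k+1}^le^{\beta\omega(j,S_j)-\Lambda(\beta)}\,\one_{S_l=y}\,\Big|\,S_k=x\Big].$$

\begin{theorem}\label{thpol}
Let $\vartheta\in\R$, and let $\beta=\beta_n>0$ lie in the critical window
$$\big(e^{\Lambda(2\beta)-2\Lambda(\beta)}-1\big)\sum_{k=1}^n\bP(S_k=S'_k)=1+\frac{\vartheta+o(1)}{\log n}.$$
Set $N=e^{\gamma_E-\vartheta}n$, where $\gamma_E$ is Euler's constant. As $n\to\infty$, the measures
$$N\,Z_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}(\lfloor Nx\rfloor,\lfloor Ny\rfloor)\,\dd x\dd y,\qquad s<t,$$
converge in finite-dimensional distributions to the critical Cauchy heat flow.
\end{theorem}

\noindent\textbf{Remark} The flow has no coupling parameter, because the coupling has been used to fix the unit of time. For $\alpha=1$, the scale $\eps(\beta)$ is given by the scalar equation of Proposition \ref{scale}; only the leading order of its logarithm is explicit. We do not treat $\alpha<1$ or higher dimensions. In those cases $\int_1^\infty\|q_t\|_2^2\,\dd t$ is finite, whereas its divergence is what makes a weak medium visible here.\\

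\noindent\textbf{Notation} We write $\lesssim$ for inequalities that hold for small $\beta$, with a constant that may depend on the model and on fixed data such as $T$ or the test functions. Limits $\beta\to0$ may be taken along a sequence.

\section{The transfer operator}
\subsection{Admissible chains}
Both models fit in the following setting, in which every object may depend on $\beta$. Let $\cY$ be a standard Borel space. Let $\xi_n=(S_n,Y_n)$ be a Markov chain on $\Z\times\cY$ whose kernel $P$ commutes with the translations of $\Z$. Let $\pi$ be a stationary law of $Y$. The product $\mu$ of the counting measure and $\pi$ is then invariant, and we denote by $P^*$ the time reversal of $P$ with respect to $\mu$. Finally, let $a(\xi,z)\ge0$, $z\in\Z$, be invariant under joint translations of $\xi$ and $z$. It measures the exposure of the state $\xi$ to the site $z$. We write $a(y,z)$ for $a((0,y),z)$.

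\begin{definition}\label{adm}
The chain is admissible if the following conditions hold, with constants independent of $\beta$.
\begin{enumerate}
\item[$(H1)$] $\sum_za(y,z)\le C$, and $\int\sum_za\,\dd\pi\to1$ as $\beta\to0$. Moreover $\sup_\beta\int\sum_{|z|>x}a\,\dd\pi\to0$ as $x\to\infty$.
\item[$(H2)$] For $n\ge1$, $P^n(\xi,\dd\xi')=P_n^\circ(\xi,\xi')\mu(\dd\xi')+R_n(\xi,\dd\xi')$, where both terms are nonnegative and translation invariant, and
$$P_n^\circ\le Cn^{-1/\alpha},\qquad\sum_{x'}P_n^\circ(\xi,(x',y'))\le C,\qquad R_n(\xi,\Z\times\cY)\le Ce^{-cn}.$$
The same holds for $P^*$.
\item[$(H3)$] Let $Y_0$ have law $\pi$. Then $\bE|S_n-S_0|^{1/2}\le Cn^{1/(2\alpha)}$. The total variation distance between the law of $(Y_0,S_n-S_0,Y_n)$ and $\pi\otimes(q_n(x))_{x\in\Z}\otimes\pi$ tends to $0$ as $(n,\beta)\to(\infty,0)$.
\end{enumerate}
\end{definition}
These conditions are invariant under time reversal. By $(H1)$ and $(H2)$,
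\begin{equation}\label{anti}
\sup_{\xi,z}\bE_\xi\,a(\xi_n,z)\lesssim(1+n)^{-1/\alpha},\qquad n\ge0 .
\end{equation}
We attach to the chain the weights
$$w_k(\xi):=\exp\sum_z\big(\beta a(\xi,z)\omega(k,z)-\Lambda(\beta a(\xi,z))\big).$$
They have mean $1$ and are independent for different $k$. Given a time scale $N$, we set
$$\eps:=N^{-1/\alpha},\qquad b:=\eps N,\qquad\iota g(x,y):=\frac1\eps\int_{\eps x}^{\eps x+\eps}g .$$
With $n=\lfloor Nt\rfloor-\lfloor Ns\rfloor$, we define the random measure $\cZ^\beta_{s,t}$ by
\begin{equation}\label{Zbeta}
\cZ^\beta_{s,t}(g,h):=\eps\int\mu(\dd\xi)\,\iota g(\xi)\,\bE_\xi\Big[\prod_{k=1}^nw_{\lfloor Ns\rfloor+k}(\xi_k)\;\iota h(\xi_n)\Big].
\end{equation}
By $(H3)$, if $g\in L^1$, $N\to\infty$, $\beta\to0$ and $n/N\to t>0$, then
\begin{equation}\label{mean}
\eps\int\big(|P^n\iota g-\iota\cP_tg|+|P^{*n}\iota g-\iota\cP_tg|\big)\,\dd\mu\longrightarrow0 .
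\end{equation}

\subsection{The two models}\label{models}
For the polymer, $\cY$ is a point and $a(x,z)=\one_{x=z}$. For any $\alpha\in[1,2)$, take a symmetric walk with $\bP(S_1=x)\sim c|x|^{-1-\alpha}$, where $c$ is such that $1-\bE\cos(\theta S_1)\sim\kappa|\theta|^\alpha$. Gnedenko's local limit theorem gives $(H2)$ and, with Scheff\'e's lemma, the convergence in $(H3)$. The moment bound in $(H3)$ follows from $1-\bE\cos(\theta S_n)\lesssim n|\theta|^\alpha$. So this chain is admissible.

For the kinetic equation, let $\xi_k$ be the path segment $(X_{k+s},\dot X_{k+s})_{0\le s\le r}$. We set $S_k:=\lfloor X_k\rfloor$, and $Y_k$ is the segment translated by $-S_k$. Let $P_0$ be the kernel of this chain. Its stationary law $\pi_0$ is obtained by taking $X_0$ uniform in $[0,1)$ and $\dot X_0$ independent with density $F$. Define
$$a(\xi_k,z):=\int_0^r\varphi(s,X_{k+s}-z)\,\dd s,\qquad U(\xi):=\sum_z\Lambda(\beta a(\xi,z)).$$
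The function $U=O(\beta^2)$ depends only on $y$. It is the self-interaction of the particle, and we absorb it into the chain.

\begin{prop}\label{kinadm}
There are $c_\beta=O(\beta^2)$ and a function $\chi=1+O(\beta^2)$ on $\cY$ such that
$$Pf:=e^{-c_\beta}\chi^{-1}P_0(e^U\chi f)$$
is the kernel of an admissible chain, with $\pi=(1+O(\beta^2))\pi_0$.
\end{prop}
\begin{proof}
See Appendix A.
\end{proof}

\subsection{Expansion of the moments}
Consider $p$ particles in states $\xi^1,\dots,\xi^p$. For $J\subset\{1,\dots,p\}$ with $|J|\ge2$, set
$$O^J:=\sum_z\prod_{j\in J}a(\xi^j,z),\qquad V^J:=\exp\Big(\sum_z\int_{\prod_{j\in J}[0,\beta a(\xi^j,z)]}\Lambda^{(|J|)}\Big(\sum_{j\in J}s_j\Big)\,\dd s\Big)-1 .$$
Writing $\Lambda$ of a sum as the sum of its mixed differences, we get, for $A\subset\{1,\dots,p\}$,
\begin{equation}\label{mayer}
\E\prod_{j\in A}w_k(\xi^j)=\prod_{J\subset A,\ |J|\ge2}(1+V^J).
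\end{equation}
Since $\Lambda''(0)=1$ and $O^J\lesssim1$,
\begin{equation}\label{Vbound}
V^J=\beta^2(1+O(\beta))\,O^J\ge0\quad\text{if }|J|=2,\qquad|V^J|\lesssim\beta^3O^J\quad\text{if }|J|\ge3 .
\end{equation}

\section{The limit covariance}
\subsection{Formal derivation of the scale}
Two particles in the same medium gain a weight of order $\beta^2$ at each meeting. Up to time $N$, they meet about
$$\cG(1/N)\text{ times},\qquad\text{where }\cG(s):=\sum_{n\ge1}e^{-sn}G_n(0).$$
The medium should therefore become visible when $\beta^2\cG(1/N)\approx1$. For $\alpha>1$ this determines $N$. For $\alpha=1$ it only determines $\log N$ to leading order, and we need an equation that holds with precision $o(\beta^2)$.

\subsection{Preliminaries on two particles}
We consider pairs $\zeta=(\xi,\xi')$ modulo joint translations, represented as $((0,y),(x',y'))$. The pair chain has the invariant measure $\mu_2=\pi(\dd y)\mu(\dd\xi')$. Write $V=V^{\{1,2\}}$ and $O=O^{\{1,2\}}$, and set
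$$\oV:=\int V\,\dd\mu_2,\qquad\nu:=V\mu_2/\oV .$$
By $(H1)$ and \eqref{Vbound}, $\oV\sim\beta^2$. Under $\nu$, the laws of $y$ and $y'$ are $\lesssim\pi$, and $x'$ is tight uniformly in $\beta$. In this section, norms and brackets are those of $L^2(\nu)$. We denote by $\Pi$ the orthogonal projection on constants and set $Q:=1-\Pi$. Define
$$B_n(\theta)f(\zeta):=\bE_\zeta\big[e^{i\theta(S_n-S_0)}(Vf)(\zeta_n)\big],$$
where $S$ is the position of the first particle.

\begin{lemma}\label{local}
Let $n\ge1$ and $u:=|\theta|n^{1/\alpha}$. Then $\|B_n(\theta)\|\lesssim\beta^2n^{-1/\alpha}$, and
\begin{align}
|\langle1,(B_n(\theta)-B_n(0))1\rangle|&\lesssim\beta^2n^{-1/\alpha}u^{1/2},\label{l1}\\
\|B_n(\theta)-B_n(0)\|&\lesssim\beta^2\big(n^{-1/\alpha}u^{1/4}+e^{-cn/2}\big).\label{l2}
\end{align}
If $(n,\beta)\to(\infty,0)$ with $u$ bounded, then
\begin{equation}\label{l3}
\|B_n(\theta)-\oV G_n(\theta)\Pi\|=o(\beta^2n^{-1/\alpha}).
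\end{equation}
\end{lemma}
\begin{proof}
Apply $(H2)$ to both particles. The part of the pair kernel that contains a factor $R_n$ has norm $\lesssim e^{-cn}$ on $L^\infty(\mu_2)$. It has norm at most $1$ on $L^1(\mu_2)$, by invariance. Since $V\lesssim\beta^2$, interpolation shows that its contribution to $B_n(\theta)$ has norm $\lesssim\beta^2e^{-cn/2}$. The other part of $B_n(\theta)$ has the following kernel with respect to $\nu$:
\begin{equation}\label{kernel}
\oV\sum_xP_n^\circ(\xi,(x,\tilde y))\,P_n^\circ(\xi',(x+\tilde x',\tilde y'))\,e^{i\theta x}=O(\beta^2n^{-1/\alpha}).
\end{equation}
This proves the first bound.

Next, integrate out the second particle with \eqref{anti}, and use $(H3)$:
$$\int\nu(\dd\zeta)\,\bE_\zeta\big[|e^{i\theta(S_n-S_0)}-1|\,V(\zeta_n)\big]\lesssim\beta^2n^{-1/\alpha}\,\bE_\pi|\theta(S_n-S_0)|^{1/2}\lesssim\beta^2n^{-1/\alpha}u^{1/2}.$$
This gives \eqref{l1}. It also bounds the $L^1(\nu\otimes\nu)$ distance between the kernels \eqref{kernel} at $\theta$ and at $0$. The square of a Hilbert--Schmidt norm is at most the product of the $L^1$ and $L^\infty$ norms of the kernel, so \eqref{l2} follows.

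For the same reason, \eqref{l3} will follow from
$$\int\nu(\dd\zeta)\sup_{|f|\le1}\big|B_n(\theta)f(\zeta)-\oV G_n(\theta)\langle1,f\rangle\big|=o(\beta^2n^{-1/\alpha}).$$
Replace the transition law of each particle in turn by $q_n(\text{displacement})\,\mu$. Each replacement costs a total variation distance, whose $\nu$-average is $o(1)$ by $(H3)$, times a factor $O(\beta^2n^{-1/\alpha})$ coming from the other particle. We are left with
$$\oV\int\nu(\dd\tilde\zeta)f(\tilde\zeta)\sum_xq_n(x)q_n(x+\tilde x'-x')e^{i\theta x}.$$
The sum is always $O(n^{-1/\alpha})$. It equals $G_n(\theta)+o(n^{-1/\alpha})$ when $x'$ and $\tilde x'$ are bounded. We conclude by tightness.
\end{proof}

\subsection{Definition of the scale}
Set $B(s,\theta):=\sum_{n\ge1}e^{-sn}B_n(\theta)$. Suppose that $s,\beta\to0$, with $\oV\cG(s)$ and $|\theta|s^{-1/\alpha}$ bounded. Then
\begin{equation}\label{rankone}
\Big\|B(s,\theta)-\oV\sum_{n\geq1}e^{-sn}G_n(\theta)\,\Pi\Big\|\longrightarrow0 .
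\end{equation}
Indeed, for a large fixed $A$, the terms $n\le A$ contribute $O(A\beta^2)$, the terms $n\ge A/s$ contribute $O(e^{-A/2})$, and \eqref{l3} applies to the others. In particular $\|QB\|+\|BQ\|\to0$.

For an operator $B$ such that $\|QB\|$ and $\|BQ\|$ are at most $\delta\le1/4$, define
$$\Upsilon(B):=\sum_{j\ge0}\langle1,B(QB)^j1\rangle .$$
The term of index $j\ge1$ equals $\langle1,BQ(QB)^j1\rangle$, so it is at most $\delta^{j+1}$ in modulus. For two such operators, telescoping gives
\begin{equation}\label{lip}
|\Upsilon(B)-\Upsilon(B')-\langle1,(B-B')1\rangle|\le C\delta\|B-B'\| .
\end{equation}
Inserting $\Pi+Q$ between consecutive factors of $B^j$, we obtain the identity of power series
\begin{equation}\label{feshbach}
\sum_{j\ge0}z^j\langle1,B^j1\rangle=\frac1{1-\Upsilon(zB)} .
\end{equation}

\begin{definition}
Set $\eta:=\oV b$. A scale $N=N(\beta)\to\infty$ is adapted if $\oV\cG(1/N)\to1$ and $\Upsilon(B(1/N,0))=1+o(\eta)$.
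\end{definition}

\begin{prop}\label{scale}
If $\alpha>1$, a scale is adapted if and only if $\beta^2b\to\sigma^2$. If $\alpha=1$, the equation $\Upsilon(B(1/N,0))=1$ has an adapted solution, and every adapted scale satisfies $\beta^2\log N\to2\pi\kappa$.
\end{prop}
\begin{proof}
By \eqref{rankone}, $\Upsilon(B(s,0))=\oV\cG(s)+o(1)$, uniformly on the interval where $\oV\cG(s)\in[1/2,2]$. If $\alpha>1$, then $\cG(1/N)\sim b\sigma^{-2}$, and the claim follows. If $\alpha=1$, then $\cG(1/N)\sim\log N/(2\pi\kappa)$. The function $s\mapsto\Upsilon(B(s,0))$ is real and continuous, so the intermediate value theorem applies.
\end{proof}
From now on, $N$ is adapted.

\subsection{Convergence to the limit covariance}
The weight of a run of meetings of duration $\tau$ is $W_0:=V(\zeta_0)$ or, for $\tau\geq1$,
$$W_\tau:=V(\zeta_0)\prod_{0<k<\tau}(1+V(\zeta_k))\;V(\zeta_\tau).$$
Set $K(\tau,x):=\int\mu_2(\dd\zeta)\,\bE_\zeta[W_\tau;\,S_\tau-S_0=x]$ and $K(\tau):=\sum_xK(\tau,x)$.

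\begin{prop}\label{renewal}
There is a measure $\cK$ satisfying \eqref{defK}. For every $\lambda>1$, the measures
$$b\sum_{\tau,x}e^{-\lambda\tau/N}K(\tau,x)\,\delta_{(\tau/N,\eps x)}$$
converge weakly to $e^{-\lambda\tau}\cK$. Moreover there is a function $\oK$, with $\oK(0)\ge\beta^2$, such that
\begin{equation}\label{major}
\bE_\zeta W_\tau\le\oK(\tau)\,O(\zeta)\ \text{ for all }\zeta,\tau,\qquad\limsup_{\beta\to0}\ b\sum_{\tau\geq0} e^{-\lambda\tau/N}\oK(\tau)\le\frac C{D(\lambda,0)},
\end{equation}
where $C$ does not depend on $\lambda$. The bounds \eqref{major} also hold for the reversed chain.
\end{prop}
\begin{proof}
Let $B=B(\lambda/N,\eps\theta)$ and $B'=B(1/N,0)$, and write $t=n/N$. By Lemma \ref{local},
$$\|B'-B\|\lesssim\beta^2\eps\sum_{n\geq1}t^{-1/\alpha}(t+t^{1/(4\alpha)})e^{-t}+\beta^2\lesssim\eta .$$
In the same way, the $n$-th term of $\langle1,(B'-B)1\rangle/\eta$ is $\lesssim N^{-1}t^{-1/\alpha}(t+t^{1/(2\alpha)})e^{-t}$, and this function of $t$ is integrable. Since $G_n(\eps\theta)=\eps G_t(\theta)$, \eqref{l3} and dominated convergence give $\langle1,(B'-B)1\rangle/\eta\to D(\lambda,\theta)$. By \eqref{lip},
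\begin{equation}\label{gap}
1-\Upsilon(B)=\eta\,(D(\lambda,\theta)+o(1)).
\end{equation}

We check that \eqref{feshbach} holds at $z=1$. First let $\theta=0$, so that the coefficients are nonnegative and $\Upsilon(B)<1$. The bound on the terms of $\Upsilon$ gives $\Upsilon(zB)\le z\Upsilon(B)+z(1-z)<1$ for $z\in[0,1]$. So the right-hand side of \eqref{feshbach} has no singularity in $[0,1]$. By Pringsheim's theorem, the radius of convergence exceeds $1$. The coefficients for $\theta\ne0$ are dominated by those for $\theta=0$, so \eqref{feshbach} holds at $z=1$ for them too.

Expanding the product in $W_\tau$, we obtain
$$b\sum_{\tau,x}e^{-\lambda\tau/N+i\eps\theta x}K(\tau,x)=\eta\sum_{j\geq0}\langle1,B^j1\rangle\longrightarrow\frac1{D(\lambda,\theta)} .$$
The measures are tight in $\tau$ because this holds for all $\lambda>1$. They are tight in $x$ by L\'evy's theorem, because $D$ is continuous. This proves the first two claims.

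Let $f_0=1$ and $f_\tau(\zeta)=\bE_\zeta[\prod_{0<k<\tau}(1+V(\zeta_k))V(\zeta_\tau)]$. Then $K(\tau)=\int Vf_\tau\,\dd\mu_2$ and $f_\tau=\sum_{l=1}^\tau\bE_\cdot[(Vf_{\tau-l})(\zeta_l)]$. By $(H2)$,
$$\|f_\tau\|_\infty\le C\sum_{l=1}^\tau\big(l^{-1/\alpha}K(\tau-l)+\beta^2e^{-cl}\|f_{\tau-l}\|_\infty\big).$$
Multiply by $e^{-\lambda\tau/N}$, sum over $\tau$ and absorb the last term. With $\oK(\tau):=2\beta^2\|f_\tau\|_\infty$, this gives
$$b\sum_\tau e^{-\lambda\tau/N}\oK(\tau)\le Cb\beta^2+C\beta^2\cG(1/N)\;b\sum_\tau e^{-\lambda\tau/N}K(\tau).$$
Now $\beta^2\cG(1/N)\to1$. Also $b\beta^2$ tends to $0$ if $\alpha=1$, and to $\sigma^2\le1/D(\lambda,0)$ if $\alpha>1$. This proves \eqref{major}. Finally, $K(\tau)$ is unchanged by time reversal, so the same argument applies to the reversed chain.
\end{proof}

\begin{prop}\label{cov}
The mean and covariance of $\cZ^\beta_{s,s+t}$ converge to those of Definition \ref{flow}$(ii)$.
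\end{prop}
\begin{proof}
The mean converges by \eqref{mean}. Let $n$ be as in \eqref{Zbeta}. We use \eqref{mayer} and expand according to the first time $k$ and the last time $k+\tau$ at which a factor $V$ is chosen. With $k'=n-k-\tau$, the covariance is
$$\eps^2\sum_{1\le k\le k+\tau\le n}\int\mu^{\otimes2}(\dd\zeta)\,(P^{*k}\iota g\otimes P^{*k}\iota g')(\zeta)\ \bE_\zeta\big[W_\tau\,(P^{k'}\iota h\otimes P^{k'}\iota h')(\zeta_\tau)\big].$$
Here pairs are not taken modulo translations. Let $x$ be the position of the first particle of $\zeta$. The quantity
$$\eps\int O(\zeta)\,\big|(P^{*k}\iota g\otimes P^{*k}\iota g')(\zeta)-(\cP_{k/N}g\;\cP_{k/N}g')(\eps x)\big|\,\mu^{\otimes2}(\dd\zeta)$$
is bounded. It tends to $0$ when $k/N\to u>0$, by \eqref{mean}, the bound $\int O\,\mu(\dd\xi')\lesssim1$, the tightness of the separation under $\nu$, and the uniform continuity of $\cP_ug'$. By \eqref{major}, replacing the first tensor product by $(\cP_{k/N}g\,\cP_{k/N}g')(\eps x)$ therefore costs $o(\eps N\sum_{\tau\le n}\oK(\tau))=o(1)$. By time reversal, we may replace the second tensor product in the same way.

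The sums over $k$ and $x$ are now Riemann sums, and the covariance equals
$$b\sum_{\tau,z}K(\tau,z)\Psi(\tau/N,\eps z)+o(1).$$
The function $\Psi$ of \eqref{Psi} is bounded, continuous and vanishes for $\tau\ge t$. Proposition \ref{renewal} gives the result.
\end{proof}

\section{Uniform bound on the moments}
For a time interval $I$, we denote by $\E_I$ the average over the variables $\omega(k,\cdot)$ with $k/N\in I$.

\begin{prop}\label{moments}
Let $p\ge2$ be an integer, $T,\gamma>0$ and $\Theta\geq1$. Let $g\le\Theta$ be a probability density and $0<u-s\le T$. For small $\beta$,
\begin{equation}\label{m1}
\E\,\cZ^\beta_{s,u}(g,1)^p\le C_{p,T,\gamma}\,\Theta^\gamma .
\end{equation}
If moreover $I\subset[s,u]$ is an interval of length $\delta\ge1/N$, then
\begin{equation}\label{m2}
\big\|\E\big(g\cZ^\beta_{s,u}-\E_I\,g\cZ^\beta_{s,u}\big)^{\otimes4}\big\|_{TV}\le C_{T,\Theta}\,(\delta^{7/5}+\beta).
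\end{equation}
The same bounds hold for the reversed family.
\end{prop}
\begin{proof}
We shift time so that the weights act at times in $[0,TN]$, increasing $T$ if needed. We allow a weight at time $0$, so that the proof also covers the reversed family.

\medskip\noindent{\em Step 1: diagrams.} Take $p$ independent particles with initial law $\eps\,\iota g\,\mu$. By \eqref{mayer}, the left-hand side of \eqref{m1} is the sum over all finite sets of \emph{bonds} $(k,J)$, $|J|\ge2$, of $\bE\prod V^J_k$. Here the subscript $k$ means evaluation at time $k$. We call such a set a diagram, and we call $\bE\prod|V^J_k|$ its weight. By inclusion-exclusion, the left-hand side of \eqref{m2} is at most the total weight of the diagrams whose bonds with $k/N\in I$ involve all four particles.

Order the bonds by time, and by a fixed order on the sets $J$ at equal times. Cut this list into \emph{blocks}. A bond with $|J|\ge3$ is a block by itself. The other blocks are the maximal runs of consecutive bonds that carry the same pair. Let $J_j$ be the set carried by block $j\in\{1,\dots,l\}$ and $\tau_j$ its duration. Let $u_j\ge0$ be the time between the end of block $j-1$ (time $0$ if $j=1$) and the start of block $j$.

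Fix $(J_j,u_j,\tau_j)_{j\le l}$. The total weight of the corresponding diagrams is at most $\bE\prod_j\mathsf W_j$. Here $\mathsf W_j$ is the run weight $W_{\tau_j}$ of the pair $J_j$, or $|V^{J_j}|$ if $|J_j|\ge3$, started at the appropriate time.

\medskip\noindent{\em Step 2: a bound that involves only times.} Set $n_0:=N\Theta^{-\alpha}$, $\bar u_1:=n_0+u_1$, and $\bar u_j:=u_j$ for $j\ge2$. We claim that
\begin{equation}\label{times}
\bE\prod_{j=1}^l\mathsf W_j\le C^l\,(1+\bar u_1)^{-1/\alpha}\prod_{j=2}^l(1+\bar u_{j-1}+u_j)^{-1/\alpha}\prod_{j=1}^l\oK(\tau_j),
\end{equation}
with an extra factor $\beta$ for each block with $|J_j|\ge3$. The constant $C$ depends only on $p$ and the model.

Let $H_j(\boldsymbol\xi)$ be the expectation of $\prod_{i\ge j}\mathsf W_i$, given that the particles are in the configuration $\boldsymbol\xi$ at the end of block $j-1$. We prove by backward induction that
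\begin{equation}\label{induction}
H_j(\boldsymbol\xi)\le A_j\,\bE_{\boldsymbol\xi}\,O^{J'}_{u_j}\qquad\text{for every pair }J'\subset J_j,
\end{equation}
where $A_l=C\oK(\tau_l)$ and $A_j=C\oK(\tau_j)(1+u_j+u_{j+1})^{-1/\alpha}A_{j+1}$. For $j=l$, this follows from \eqref{major} and \eqref{Vbound}.

Suppose that $J_j$ is a pair. Since $J_{j+1}\ne J_j$, there is a pair $J''\subset J_{j+1}$ containing a particle $i\notin J_j$. By the Markov property,
$$H_j(\boldsymbol\xi)\le A_{j+1}\,\bE_{\boldsymbol\xi}\big[\mathsf W_j\,O^{J''}_{u_j+\tau_j+u_{j+1}}\big].$$
Particle $i$ is independent of $\mathsf W_j$ and of its partner in $J''$. Integrating it out with \eqref{anti} gives a factor $C(1+u_j+u_{j+1})^{-1/\alpha}$. Then \eqref{major} gives \eqref{induction}.

Suppose that $|J_j|\ge3$. By \eqref{anti}, $\sup H_{j+1}\le CA_{j+1}(1+u_{j+1})^{-1/\alpha}$. Integrating out one particle of $J_j\setminus J'$ gives
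$$\bE_{\boldsymbol\xi}\mathsf W_j\le C\beta^3(1+u_j)^{-1/\alpha}\,\bE_{\boldsymbol\xi}\,O^{J'}_{u_j}.$$
Since $(1+u_j)(1+u_{j+1})\ge1+u_j+u_{j+1}$ and $\beta^3\le\beta\oK(0)$, we get \eqref{induction} with the extra factor $\beta$.

Finally, the initial law is at most $\eps\Theta\mu=n_0^{-1/\alpha}\mu$, and this bound persists at all times. So for the first block we may replace $1+n$ by $1+n_0+n$ in \eqref{anti}. This proves \eqref{times}.

\medskip\noindent{\em Step 3: summation.} For $0<\gamma\le1/2$, set $\psi_\gamma(u):=(N/(1+u))^\gamma$. For $1\le\lambda\le N$ and $u\ge0$,
\begin{equation}\label{schur}
\sum_{u'\ge0}(1+u+u')^{-1/\alpha}e^{-\lambda u'/N}\psi_\gamma(u')\le C_\gamma\,b\,\lambda^{1/\alpha-1}\psi_\gamma(u).
\end{equation}
For $\alpha=1$, drop the exponential and split the sum at $u'=u$. For $\alpha>1$, use $(1+u+u')^{-1/\alpha}\le(1+u)^{-\gamma}(1+u')^{\gamma-1/\alpha}$.

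Since $\sum_j(u_j+\tau_j)\le TN$, we may multiply the right-hand side of \eqref{times} by
$$C_T\,e^{\lambda T}\,\psi_\gamma(\bar u_l)\prod_je^{-\lambda(u_j+\tau_j)/N}\ge1 .$$
We then sum over $(J_j,u_j,\tau_j)$ for $j=l,l-1,\dots,1$. By \eqref{schur} and \eqref{major}, each summation reproduces the function $\psi_\gamma$ and gives a factor at most $C_{p,\gamma}\lambda^{1/\alpha-1}/D(\lambda,0)$, for small $\beta$. This factor tends to $0$ as $\lambda\to\infty$. Indeed, $D(\lambda,0)\to\infty$ if $\alpha=1$, and $D(\lambda,0)\to\sigma^{-2}$ if $\alpha>1$. We fix $\lambda$ so that it is at most $1/2$.

In the last summation we use $\psi_\gamma(\bar u_1)\le\psi_\gamma(u_1)$ and \eqref{schur} with $u=n_0$. The total weight of the diagrams with $l$ blocks is then $\lesssim2^{-l}\psi_\gamma(n_0)\le2^{-l}\Theta^{\alpha\gamma}$. Since $\gamma$ is arbitrarily small, this proves \eqref{m1}.

\medskip\noindent{\em Step 4: proof of \eqref{m2}.} Constants may now depend on $\Theta$. By Steps 2 and 3, the diagrams that contain a bond with $|J|\ge3$ have total weight $O(\beta)$. In every other diagram that contributes, two consecutive blocks $j$ and $j+1$ both have a bond in the window $NI$. So block $j$ ends in the window, and $u_{j+1}\le\delta N$.

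In \eqref{times}, bound each of the two factors that contain $\bar u_1$ by $\Theta\eps$. When the other variables are fixed, block $j$ ends in the window for at most $2\delta N$ values of $u_1$. Hence the sum over $(u_1,\tau_1)$, with one factor $\eps$, is
$$\lesssim\delta N\eps\sum_\tau e^{-\lambda\tau/N}\oK(\tau)\lesssim\delta .$$
Next, $\one_{u_{j+1}\le\delta N}\lesssim\delta^{2/5}\psi_{2/5}(u_{j+1})$. Choose $\lambda$ as in Step 3 for both $\gamma=1/10$ and $\gamma=1/2$. We sum over the blocks $l,\dots,j+2$ with $\psi_{1/10}$, and over the blocks $j+1,\dots,3$ with $\psi_{1/10}\psi_{2/5}=\psi_{1/2}$. The sum over $(u_2,\tau_2)$, with the other factor $\eps$, is
$$\lesssim\eps\sum_ue^{-\lambda u/N}\psi_{1/2}(u)\sum_\tau e^{-\lambda\tau/N}\oK(\tau)\lesssim1 .$$
There are fewer than $l$ choices of $j$, so the total is $\lesssim\delta^{7/5}\sum_ll2^{-l}$.
\end{proof}

\section{Summary of the results}
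For $\psi\in C_c(\R^2)$ and an interval $I$, set $\Xi^\beta(\psi\one_I):=(\eps/N)^{1/2}\sum_{k/N\in I,\,z}\psi(k/N,\eps z)\,\omega(k,z)$.

\begin{prop}\label{recap}
Consider an admissible chain with an adapted scale. Every sequence $\beta\to0$ has a subnet along which all finite-dimensional distributions of $(\cZ^\beta,\Xi^\beta)$ converge. For any such limit $(\cZ,\Xi)$:
\begin{enumerate}
\item[$(a)$] $\cZ$ is a heat flow of index $\alpha$ with finite moments, and $\Xi$ is a white noise;
\item[$(b)$] the restrictions of the pair to intervals with disjoint interiors are independent;
\item[$(c)$] if $\alpha=1$, then $\cZ_{s,t}(g,h)$ and $\Xi(\psi\one_{[s,t]})$ are uncorrelated.
\end{enumerate}
The convergence also holds jointly for the finite measures $g\cZ^\beta_{s,t}$ and $\cZ^\beta_{s,t}h$, in the weak topology, for nonnegative $g,h\in L^1$.
\end{prop}
\begin{proof}
Bounds on the means give tightness, and Tychonoff's theorem gives the subnet. Independence passes to the limit, and $\Xi$ is a white noise by the central limit theorem. By \eqref{m1}, all moments converge. With Proposition \ref{cov}, this gives $(ii)$. The last assertion follows from $\E\|g\cZ^\beta-g'\cZ^\beta\|_{TV}\le\|g-g'\|_1$ and from \eqref{mean}, which prevents a loss of mass at infinity. So \eqref{m1} implies \eqref{ax1}.

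We turn to \eqref{ax2}. Let $I=(t,t']$ and $h\in C_c(\R)$. The variable $\E_I\cZ^\beta_{s,u}(g,h)$ is given by \eqref{Zbeta} with no weights in $I$, so the chain crosses $I$ with a kernel $P^n$. The variable $\cZ^\beta_{s,t}\cP_{t'-t}\cZ^\beta_{t',u}(g,h)$ is given by the same formula with $P^n$ replaced by another kernel $\tilde P$. This kernel moves a uniform point of the current cell according to $\cP_{t'-t}$, records the new cell, and resamples $Y$ from $\pi$. The weights are positive and have mean $1$. Therefore the $L^1(\PP)$ distance between the two variables is at most
$$\|h\|_\infty\int\|P^n((0,y),\cdot)-\tilde P((0,y),\cdot)\|_{TV}\,\pi(\dd y),$$
which tends to $0$ by $(H3)$.

The second variable is a continuous function of two finite measures, so it converges in law to $\cZ_{s,t}\cP_{t'-t}\cZ_{t',u}(g,h)$, jointly with the rest. By \eqref{m1} with $p=6$ and Jensen's inequality, the fourth mixed moments of $(\cZ^\beta_{s,u}-\E_I\cZ^\beta_{s,u})(g,h)$ converge. Sums of tensor products are dense in $C_0(\R^4)$, so \eqref{m2} implies \eqref{ax2}. The reversed bounds are obtained in the same way.

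Finally, $\E[w_k(\xi)\omega(k,z)]=\Lambda'(\beta a(\xi,z))$, and the sum of this over $z$ is $O(\beta)$. So the covariance in $(c)$ is $O(\beta N(\eps/N)^{1/2})=O(\beta b^{1/2})$ before the limit. For $\alpha=1$ we have $b=1$, and $(c)$ follows.
\end{proof}

\section{Tightness}
This section concerns the kinetic equation, with the chain of Proposition \ref{kinadm} and an adapted scale.

\begin{prop}\label{tight}
The family $(\rho^\eps)$ is tight in $C([0,T],\mathcal M)$ as $\beta\to0$. For every $t$ and every compactly supported Lipschitz function $h$, $\int\rho^\eps(t)h-\cZ^\beta_{0,t}(\rho_0,h)$ tends to $0$ in probability.
\end{prop}
\begin{proof}
It suffices to prove tightness of the real processes $t\mapsto\int\rho^\eps(t)h$.

\medskip\noindent{\em Step 1: passage to the chain.} Let $n=\lfloor Nt\rfloor$. Since $\omega$ is bounded,
$$\int_0^{Nt}m(s,X_s)\,\dd s=\sum_{k=1}^n\sum_za(\xi_k,z)\omega(k,z)+O(1),$$
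with a deterministic bound. Let $M_n$ be the law of $\xi_n$ under $P$, weighted by $\prod_{k=1}^nw_k(\xi_k)$, with the initial law induced by $f_0$. Let $M^*$ be the supremum over $n$ of its total mass. By \eqref{FK} and the definition of $P$,
$$\int\rho^\eps(t)h=M_n\big(h(\eps X_{Nt})\big)+O(\beta M^*),$$
where $X_{Nt}$ is read from the segment $\xi_n$. The total mass of $M_n$ is a nonnegative martingale. Hence, for any finite initial measure $M_0$,
\begin{equation}\label{maximal}
\PP(M^*>x)\le\|M_0\|_{TV}/x .
\end{equation}

\medskip\noindent{\em Step 2: the initial datum.} Fix an integer $j$. Up to time $j$, the weights and the density of $P$ with respect to $P_0$ are $1+O(j\beta)$, with deterministic bounds. During this time the position $\eps X$ moves by $o(1)$, and the velocity is resampled from $F$ except with probability $e^{-j}$. Translations are continuous in $L^1$. So the versions of $M_j$ started from $f_0$ and from $\eps\,\iota\rho_0\,\mu$ differ by at most a deterministic measure of mass $O(e^{-j})+o(1)$.

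By \eqref{maximal}, applied from time $j$, the two versions stay uniformly close in probability afterwards. Before time $j$, both give $\int\rho_0h+o(1)$. Since $j$ is arbitrary, we may assume that $M_0=\eps\,\iota\rho_0\,\mu$. By \eqref{maximal} again, we may assume that $\rho_0$ is bounded.

\medskip\noindent{\em Step 3: fast particles.} For $n\ge j$ we have $M_n\le e^{Cj\beta}M_{n-j}P^j$, and for $n<j$ we have $M_n\le e^{Cj\beta}M_0P^n$. Let $\phi$ be a function with $|\phi(x,y)|\le\bar\phi(y)\le C$. By $(H2)$, when $j\beta\le1$,
\begin{equation}\label{fast}
\sup_n|M_n\phi|\lesssim M^*\Big(\int\bar\phi\,\dd\pi+e^{-cj}\Big).
\end{equation}
Apply this to $\phi=h(\eps X_{Nt})-\iota h$, for which we can take $\bar\phi$ independent of $t$ with $\int\bar\phi\,\dd\pi\to0$. We find that $\int\rho^\eps(t)h-M_{\lfloor Nt\rfloor}\iota h\to0$ in probability, uniformly in $t$. This proves the second assertion.

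\medskip\noindent{\em Step 4: oscillations.} Let $\delta>0$ and $n_i=\lfloor i\delta N\rfloor$. For $n_{i-1}\le n\le n_i$, the process $M_nP^{n_i-n}\iota h$ is a martingale. By \eqref{m2}, its total increment has fourth moment $\lesssim\delta^{7/5}+\beta$. By Doob's inequality, the probability that one of these $O(1/\delta)$ martingales moves by more than $x$ is $\lesssim x^{-4}(\delta^{2/5}+\beta/\delta)$.

Moreover, \eqref{fast} and $(H3)$ give
$$\max_i\max_{n_{i-1}\le n\le n_i}\big|M_n(P^{n_i-n}\iota h-\iota h)\big|\lesssim M^*\big(\delta^{1/(2\alpha)}+\eps+e^{-cj}\big).$$
We let $\beta\to0$, then $j\to\infty$ and $\delta\to0$. The modulus of continuity of $t\mapsto\int\rho^\eps(t)h$ tends to $0$ in probability in this limit, which proves tightness.
\end{proof}

\section{Convergence}\label{conv}
It remains to show that all the limits in Proposition \ref{recap} have the same law.

\begin{prop}\label{unique}
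Two heat flows of index $\alpha$ have the same finite-dimensional distributions. Moreover, if a pair $(\cZ,\Xi)$ satisfies $(a)$, $(b)$ and the conclusion of $(c)$ in Proposition \ref{recap}, then $\cZ$ and $\Xi$ are independent.
\end{prop}
\begin{proof}
Let $\cZ$ and $\cZ'$ be independent heat flows. Consider a vector with finitely many coordinates of the form $\cZ_{s,u}(g,h)$, where $g,h\in C_c(\R)$ are nonnegative. Let $\Phi$ be a bounded function of this vector with three bounded derivatives. For small $\delta$, choose times $t_0<\dots<t_M$ with spacings in $[\delta/2,\delta]$ that include all the times $s$ and $u$, with $M\lesssim1/\delta$. Set $\ell:=\delta^3$.

Define vectors $H_0,\dots,H_M$, coordinate by coordinate, by
$$H_i:=\begin{cases}\cP_\ell\cZ'_{s+\ell,u}(g,h)&\text{if }t_i\le s,\\ \cZ_{s,t_i}\cP_\ell\cZ'_{t_i+\ell,u}(g,h)&\text{if }s<t_i<u,\\ \cZ_{s,u}(g,h)&\text{if }t_i\ge u .\end{cases}$$
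Then $H_M$ is the vector built from $\cZ$. By \eqref{ax2}, $H_0$ is within $O(\ell^{7/20})$ in $L^4$ of the vector built from $\cZ'$.

Fix $i\ge1$. Let $\mathcal F$ be generated by the restrictions of both flows to $(-\infty,t_{i-1}]$ and to $[t_i,\infty)$. The coordinates for which $[t_{i-1},t_i]\not\subset[s,u]$ are $\mathcal F$-measurable and are the same in $H_{i-1}$ and $H_i$. We leave them unchanged in the vectors $U,U',U_0$ defined below. For each other coordinate, define the $\mathcal F$-measurable functions
$$g_i:=g\cZ_{s,t_{i-1}}\cP_\ell,\qquad h_i:=\cP_\ell\cZ'_{t_i+\ell,u}h\quad(h_i:=h\text{ if }t_i=u).$$
Then $H_i=\cZ_{s,t_i}(g,h_i)$ and $H_{i-1}=\cZ'_{t_{i-1}+\ell,u}(g_i,h)$. Set
$$U:=\cZ_{t_{i-1}+\ell,t_i}(g_i,h_i),\qquad U':=\cZ'_{t_{i-1}+\ell,t_i}(g_i,h_i),\qquad U_0:=\cP_{t_i-t_{i-1}-\ell}(g_i,h_i).$$

Since $q_\ell\lesssim\ell^{-1/\alpha}$, the bound \eqref{ax1} for $\cZ'$ and for $\cZ^*$ gives, for any $\gamma>0$,
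$$\sup_x\E\,h_i(x)^4+\sup_x\E\,g_i(x)^4\lesssim\delta^{-4\gamma}.$$
If a random signed measure $\Delta$ is independent of $h_i$, then Fubini's theorem and H\"older's inequality give
$$\E\,\Delta(h_i)^4=\int\E[\Delta^{\otimes4}](\dd y)\;\E\prod_{j=1}^4h_i(y_j)\le\|\E\Delta^{\otimes4}\|_{TV}\,\sup_x\E\,h_i(x)^4 .$$
We apply this to the measures in \eqref{ax2}; the use of Fubini's theorem is justified by \eqref{ax1}.

The variables $U$ and $U_0$ are obtained from $H_i$ by removing the disorder of $\cZ$ from $[t_{i-1},t_{i-1}+\ell]$ and from $[t_{i-1},t_i]$, respectively. Likewise, $U'$ and $U_0$ are obtained from $H_{i-1}$ by removing the disorder of $\cZ'$ from intervals of lengths at most $\ell$ and $\delta$. For these we use the reversed bound, with $g_i$ in place of $h_i$. We obtain
\begin{equation}\label{exchange}
\|H_i-U\|_4+\|H_{i-1}-U'\|_4\lesssim\delta^{21/20-\gamma},\qquad\|U-U_0\|_4+\|U'-U_0\|_4\lesssim\delta^{7/20-\gamma}.
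\end{equation}

By $(i)$, the flows on $[t_{i-1}+\ell,t_i]$ are independent of $\mathcal F$. By $(ii)$, the measures $\E\cZ$ and $\E\cZ^{\otimes2}$ coincide with those of $\cZ'$. So, given $\mathcal F$, the vectors $U$ and $U'$ have the same mean $U_0$ and the same covariance matrix. A Taylor expansion of $\Phi$ at $U_0$ and \eqref{exchange} give
$$|\E\Phi(H_i)-\E\Phi(H_{i-1})|\lesssim\delta^{21/20-3\gamma}.$$
The sum over $i$ is $\lesssim\delta^{1/20-3\gamma}$. We take $\gamma<1/60$ and let $\delta\to0$. This proves the first assertion.

For the second, let $\cZ'$ be a heat flow and $\Xi'$ a white noise, independent of each other and of $(\cZ,\Xi)$. Include $\Xi$ and $\Xi'$ in the definition of $\mathcal F$, and let $[t_0,t_M]$ contain the time supports of the test functions $\psi$. Add to $H_i$ the coordinates $\Xi(\psi\one_{t\le t_i})+\Xi'(\psi\one_{t>t_i})$. For them, set
$$U_0:=\Xi(\psi\one_{t\le t_{i-1}})+\Xi'(\psi\one_{t>t_i}),\qquad U:=U_0+\Xi(\psi\one_{[t_{i-1}+\ell,t_i]}),$$
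and define $U'$ in the same way with $\Xi'$. The bounds \eqref{exchange} remain true, since these differences are Gaussian with variances $O(\ell)$ and $O(\delta)$. The conditional covariances of $U$ and $U'$ still agree, because the new cross terms vanish for both. Hence $(\cZ,\Xi)$ and $(\cZ',\Xi')$ have the same law.
\end{proof}

\noindent Propositions \ref{recap} and \ref{unique} together give the general form of our result.

\begin{theorem}\label{general}
For every admissible chain and every adapted scale, $\cZ^\beta$ converges in finite-dimensional distributions to the heat flow of index $\alpha$. If $\alpha=1$, the convergence is joint with that of $\Xi^\beta$ to an independent white noise.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thflow}]
Existence and finiteness of the moments follow from Proposition \ref{recap}, applied to the polymer of Section \ref{models}. Uniqueness is Proposition \ref{unique}.

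For $\alpha>1$, it is enough to identify the limit for one polymer. This is done in \cite{CSZ1}, and we recall the argument. Let $\Xi$ be a white noise, and let $\omega(k,z)$ be its normalized integral over $[(k-1)/N,k/N)\times[\eps z,\eps z+\eps)$. Expand \eqref{Zbeta} in the variables $e^{\beta\omega-\beta^2/2}-1$. In the term of order $j$, replacing these variables by $\beta\omega$ makes an error $o(1)$ in $L^2$. We are left with $(\beta^2b)^{j/2}$ times a multiple Wiener integral, and $\beta^2b\to\sigma^2$. For $s=0$ and fixed times $t_1<\dots<t_j$, the local limit theorem shows that its kernel converges in $L^2(\R^j)$ to
$$\cP_{t_1}g(x_1)\prod_{i=2}^jq_{t_i-t_{i-1}}(x_i-x_{i-1})\;\cP_{t-t_j}h(x_j).$$
The squared norm of the kernel is at most $C^j\prod_{i\ge2}(t_i-t_{i-1})^{-1/\alpha}$. Since $\alpha>1$, this is integrable on the simplex, and the integrals are summable in $j$. By dominated convergence, $\cZ^\beta_{s,t}(g,h)$ converges in $L^2$ to the Wiener chaos series of the It\^o solution of \eqref{she}.
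\end{proof}

\begin{proof}[Proof of Theorem \ref{thkin}]
Take $c_\beta$ from Proposition \ref{kinadm} and $\eps=N^{-1/\alpha}$ from Proposition \ref{scale}. For $\alpha>1$ we have $b=\eps^{1-\alpha}$, so the choice $\beta=\sigma\eps^{(\alpha-1)/2}$ is adapted. For $\alpha=1$ we have $2\pi\kappa=2\pi^2\kappa_0$. Proposition \ref{tight} gives tightness and reduces the finite-dimensional distributions of $\rho^\eps$ to those of $\rho_0\cZ^\beta_{0,t}$. These converge by Theorem \ref{general} and the last assertion of Proposition \ref{recap}. Finally, $\Xi^\eps(\psi)-\Xi^\beta(\psi)\to0$ in $L^2$, because $\varphi$ has integral $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thpol}]
Here $L^2(\nu)$ has dimension one, and $\eta=\oV=e^{\Lambda(2\beta)-2\Lambda(\beta)}-1\sim2\pi\kappa/\log n$. Moreover
$$\Upsilon(B(1/N,0))=\oV\sum_{k\geq1}e^{-k/N}\bP(S_k=S'_k).$$
Since $\bP(S_k=S_k')\sim1/(2\pi\kappa k)$, for $N=cn$ we have
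$$\sum_{k\geq1}\big(e^{-k/N}-\one_{k\le n}\big)\bP(S_k=S'_k)\longrightarrow\frac1{2\pi\kappa}\int_0^\infty\big(e^{-t/c}-\one_{t\le1}\big)\frac{\dd t}t=\frac{\log c-\gamma_E}{2\pi\kappa}.$$
Thus $\Upsilon(B(1/N,0))=1+(\vartheta+\log c-\gamma_E+o(1))/\log n$. The scale $N=e^{\gamma_E-\vartheta}n$ is therefore adapted, and Theorem \ref{general} applies.
\end{proof}

\section*{Appendix A}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\begin{proof}[Proof of Proposition \ref{kinadm}]
{\em Step 1: a minorization.} Let $r_0=r+3$, and let the segment $\xi_0$ end at $(x,v)$ at time $r$. Consider the event that there are exactly two collisions in $[r,r+3]$, at times $r+s_1$ and $r+s_2$ with $s_1\in[0,1]$ and $s_2\in[2,3]$. If $v_1$ and $v_2$ are the new velocities, then
$$X_{r_0}=x+s_1v+(s_2-s_1)v_1+(3-s_2)v_2 .$$
Fix $s_1$, $s_2$ and $v_2$ with $|v_2|\le1$. By \eqref{tail}, for all integers $j$ with $|j|\ge j_0$, the density of $X_{r_0}$ on $\lfloor x+s_1v\rfloor+j+[0,1)$ is at least $c|j|^{-1-\alpha}$. Hence there is $c_0>0$ such that
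\begin{equation}\label{minor}
P_0^{r_0}\ge2c_0\,\mathsf M,\qquad\mathsf M(\xi_0,\cdot):=\text{law of }\big(\lfloor x+s_1v\rfloor+\mathsf J,\ Y'\big).
\end{equation}
Here $s_1$, $\mathsf J$ and $Y'$ are independent, $s_1$ is uniform, and $\bP(\mathsf J=j)$ is proportional to $|j|^{-1-\alpha}\one_{|j|\ge j_0}$. The law $\nu_0$ of $Y'$ is $\pi_0$ conditioned on $|\dot X_0|\le1$. The variable $\mathsf J$ is symmetric and aperiodic, and
\begin{equation}\label{charJ}
|\bE e^{i\theta\mathsf J}|\le e^{-c|\theta|^\alpha},\qquad|\theta|\le\pi .
\end{equation}
Since $F$ is even, $(X_{-t},-\dot X_{-t})$ is a process of the same kind. So $P_0^*$ satisfies the same minorization, provided that each segment is located by its other end. This change of labels does not affect $(H2)$.

\medskip\noindent{\em Step 2: the tilted chain.} By \eqref{minor}, the chain $Y$ satisfies Doeblin's condition. So $1$ is a simple isolated eigenvalue of $P_0$, and of $P_0^*$, on the bounded functions on $\cY$. Multiplication by $e^U$ is a perturbation of norm $O(\beta^2)$. Hence there are $\chi,\chi^*=1+O(\beta^2)$ and $c_\beta=O(\beta^2)$ with
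$$P_0(e^U\chi)=e^{c_\beta}\chi,\qquad P_0^*(e^U\chi^*)=e^{c_\beta}\chi^* .$$
The two eigenvalues agree by duality. Then $P$ is a Markov kernel, its stationary law $\pi$ is proportional to $e^U\chi\chi^*\pi_0$, and $P^*f=e^{-c_\beta}(\chi^*)^{-1}P_0^*(e^U\chi^*f)$. In particular $P=(1+O(\beta^2))P_0$ and $P^*=(1+O(\beta^2))P_0^*$.

Condition $(H1)$ follows, because $\int\sum_za\,\dd\pi_0=\iint\varphi=1$. Since $F$ and $\varphi(t,\cdot)$ are even, $P$ and $\mathsf M$ commute with the reflection $(x,v)\mapsto(-x,-v)$, and $\nu_0$ is symmetric.

\medskip\noindent{\em Step 3: splitting and $(H2)$.} Write $P^{r_0}=c_0\mathsf M+(1-c_0)P'$, and define $P_0'$ in the same way from $P_0$. By \eqref{minor}, these are Markov kernels for small $\beta$, and $P'=(1+O(\beta^2))P'_0$. We realize each group of $r_0$ steps by tossing an independent coin. With probability $c_0$ we use $\mathsf M$, and we call this a regeneration. Otherwise we use $P'$.

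Write $n=n'r_0+n''$ with $0\le n''<r_0$. Let $A_n$ be the event that there are more than $c_0n'/2$ regenerations among the $n'$ tosses. Its complement has probability at most $Ce^{-cn}$ and defines $R_n$. Each regeneration adds to $S_n$ a copy of $\mathsf J$ that is independent of everything else. By \eqref{charJ} and Fourier inversion,
$$\bP_\xi(A_n,\ S_n=x,\ Y_n\in\cdot)\lesssim n^{-1/\alpha}\,\bP_\xi(A_n,\ Y_n\in\cdot).$$
Decomposing according to the last regeneration, we get
\begin{equation}\label{last}
\bP_\xi(A_n,\ Y_n\in\cdot)\le\sum_{j\ge0}c_0(1-c_0)^j\,\nu_0P'^jP^{n''}=\pi .
\end{equation}
The equality is obtained by iterating $\pi=c_0\nu_0+(1-c_0)\pi P'$. This proves $(H2)$ for $P$, and the same proof applies to $P^*$.

\medskip\noindent{\em Step 4: cycles.} Let $|y|$ be the largest speed on the segment $y$, and let $x\ge1$. Under $\pi$ and under $\nu_0$, the event $|y|>x$ has probability $\lesssim x^{-\alpha}$. Start from a state with $|y|\le x$. Under $P_0^{r_0}$, except with probability $\lesssim x^{-\alpha}$, no new velocity exceeds $x$. In that case the next state also satisfies $|y|\le x$, and $S$ moves by at most $r_0x+1$. The same is true for $\mathsf M$ and $P'$, which are $\lesssim P_0^{r_0}$, and for fewer than $r_0$ steps of $P$. So, given the coins, the displacement $\Delta$ over at most $l$ groups of steps, started from $\pi$ or $\nu_0$, satisfies
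\begin{equation}\label{cycletail}
\bP(|\Delta|>x)\lesssim l^{1+\alpha}x^{-\alpha}\le l^3x^{-\alpha}.
\end{equation}

A cycle runs from one regeneration to the next, and its number $l$ of groups is geometric with mean $1/c_0$. Given the coins, the displacements of the cycles are independent and symmetric. Let $\Phi^\beta_l$ be the characteristic function of the displacement of a cycle of length $l$. By \eqref{cycletail} and \eqref{charJ},
\begin{equation}\label{charcycle}
0\le1-\Phi_l^\beta(\theta)\lesssim l^3|\theta|^\alpha,\qquad|\Phi^\beta_l(\theta)|\le e^{-c|\theta|^\alpha}\quad\text{for }|\theta|\le\pi .
\end{equation}
The law of such a cycle has density $e^{O(l\beta^2)}$ with respect to its law at $\beta=0$. So $|\Phi_l^\beta-\Phi_l^0|\le(e^{Cl\beta^2}-1)(1-\Phi^0_l)$. Averaging over $l$ gives
\begin{equation}\label{compare}
\bE\,|\Phi^\beta_l(\theta)-\Phi^0_l(\theta)|\lesssim\beta^2|\theta|^\alpha .
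\end{equation}

\medskip\noindent{\em Step 5: proof of $(H3)$.} Let $Y_0$ have law $\pi$. Write $S_n-S_0=\Delta'+\Sigma+\Delta''$. Here $\Sigma$ is the displacement over the complete cycles, $\Delta'$ is the displacement up to the first regeneration, and $\Delta''$ is the rest. If there is no regeneration, we put everything in $\Delta'$. By \eqref{cycletail}, $\Delta'$ and $\Delta''$ have tails $\lesssim x^{-\alpha}$, uniformly in $n$ and $\beta$. By \eqref{charcycle}, $1-\bE\cos(\theta\Sigma)\lesssim n|\theta|^\alpha$, so $\bP(|\Sigma|>x)\lesssim nx^{-\alpha}$. This gives the moment bound in $(H3)$.

Fix $\theta$ and set $\theta_n=\theta n^{-1/\alpha}$. Let $l_1,l_2,\dots$ be the lengths of the cycles. The variables $n(1-\Phi^\beta_{l_j}(\theta_n))$ are i.i.d.\ and $\lesssim l_j^3$. The number of complete cycles is $(c_0/r_0+o(1))n$. By the law of large numbers, the characteristic function of $\Sigma$ given the coins satisfies
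\begin{equation}\label{lln}
\prod_j\Phi^\beta_{l_j}(\theta_n)=\exp\Big(-\frac{c_0n}{r_0}\,\bE\big[1-\Phi^\beta_l(\theta_n)\big]\Big)+o(1)
\end{equation}
in probability, uniformly in $\beta$.

At $\beta=0$, $S_n-S_0$ is, up to a tight error, a sum of $(1+o(1))n$ independent flights $\tau v$, where $\tau$ is exponential and $v$ has density $F$. By \eqref{tail}, $1-\bE\cos(\theta\tau v)\sim\kappa|\theta|^\alpha$ as $\theta\to0$. So $n^{-1/\alpha}\Sigma$ converges in law to $q_1$, and the exponent in \eqref{lln} tends to $-\kappa|\theta|^\alpha$. By \eqref{compare}, the exponent has the same limit as $(n,\beta)\to(\infty,0)$.

On $A_n$, the second bound of \eqref{charcycle} dominates the product in \eqref{lln}. By Fourier inversion and Scheff\'e's lemma, the total variation distance between $q_n$ and the law of $\Sigma$ given the coins tends to $0$ in probability. Given the coins, on $A_n$, the variables $(Y_0,\Delta')$, $\Sigma$ and $(\Delta'',Y_n)$ are independent. Tight shifts change $q_n$ by $o(1)$ in total variation. Finally, by \eqref{last}, the law of $(Y_0,Y_n)$ is within $Ce^{-cn}$ of $\pi\otimes\pi$. This proves $(H3)$.
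\end{proof}

\end{document}
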